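\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{\mathbb R}
\newcommand\Rn{\mathcal R}
\newcommand\Nl{\mathcal N}
\newcommand\Lo{\mathcal L}
\newcommand\M{\mathcal M}
\newcommand\T{\mathcal T}
\newcommand\B{\mathcal B}
\newcommand\eps{\epsilon}
\newcommand\pd{\partial}
\DeclareMathOperator\diam{diam}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{mfd}{Manifold Theorem}
\newtheorem*{hyp}{Hyperbolicity Theorem}
\newtheorem*{rig}{Rigidity Theorem}
\newtheorem*{uni}{Parameter Universality Theorem}
\newtheorem*{bounds}{Real Bounds}
\newtheorem*{spacelemma}{Space Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Hyperbolicity and rigidity in Lorenz renormalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Martens and Winckler discovered that renormalization can be unstable inside a topological class of Lorenz maps, and they conjectured what such a class looks like. We prove their conjecture for every real critical exponent $\alpha>1$ and every monotone type $(a,b)$ with $a,b\ge N(\alpha)$. The class is a manifold of codimension two. It contains a unique fixed point of renormalization, which is hyperbolic with exactly three unstable directions. A single real invariant classifies the attractors up to smooth conjugacy, vanishes precisely on the stable manifold, and determines how fast bifurcations accumulate. Neither the distortion of the maps nor the ratio $a/b$ is restricted.
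\end{abstract}
\maketitle

\section{Introduction}

Renormalization explains why the small scale geometry of an attractor often depends only on its topology. For unimodal maps and critical circle maps of stationary type, the renormalizations of all maps in a topological class converge to one hyperbolic fixed point. Rigidity and the universal scaling of bifurcation diagrams follow from this \cite{AL,FMP,Y}.

Lorenz maps behave differently, because the relative position of their discontinuity moves under renormalization. Martens and Winckler \cite{MW} studied monotone types $(a,b)$ with $a/b$ fixed and $b$ large. They found a fixed point whose unstable manifold has dimension at least three, and an open set of topologically equivalent maps whose renormalizations degenerate. Among maps of small distortion, they showed that the remaining ones have convergent subsequences of renormalizations. They conjectured that the class is a manifold of codimension two, that the fixed point is hyperbolic with exactly three unstable directions and attracts every map that does not degenerate, that the degenerating maps are foliated by rigidity classes of codimension one, and that there are two universal scaling laws in parameter space. Winckler \cite{W2} later made this picture case (B) of his Lorenz Renormalization Conjecture, for which he gave numerical evidence. See also the Rigidity Conjecture of \cite{MPW}.

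Other work on Lorenz renormalization includes a computer assisted proof of a hyperbolic fixed point of type $(1,2)$ for $\alpha=2$ \cite{W1}, real bounds and periodic points for other ranges of monotone types \cite{G,MW14}, and complex bounds for analytic maps that have real bounds \cite{GG}. As far as we know, a description of a whole topological class has not been obtained for any type.

In this paper we give such a description. There are two main steps. The first shows that every infinitely renormalizable map with long return times eventually has small distortion. The second is an estimate for the derivative of renormalization that holds uniformly in the position of the discontinuity, so that it covers the degenerating maps as well.

\subsection{Results}

Fix $\alpha>1$. There is an $N=N(\alpha)$ for which the following four theorems hold. The space $\Lo$ of Lorenz maps is that of \cite{MW}, and we give it the $C^3$ topology; see \S\ref{prelim}. Since $\Lo$ is defined by a Schwarzian inequality, a \emph{submanifold} will mean the intersection of $\Lo$ with a submanifold of the space of all $C^3$ maps of the same form.

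\begin{mfd}
Let $(a_n,b_n)$ be any sequence with $a_n,b_n\ge N$. The maps in $\Lo$ that are infinitely renormalizable with these types form a nonempty $C^1$ submanifold of codimension two.
\end{mfd}

Now fix $a,b\ge N$ and let $\T\subset\Lo$ be the set of infinitely $(a,b)$--renormalizable maps. Let $c_n\in(0,1)$ be the critical point of the $n$-th renormalization $\Rn^nf$, and put $t_n=\log(c_n/(1-c_n))$. Define
\[
\theta_-=\frac{b(1-\alpha^{-a})+1-\alpha}{\alpha-\alpha^{-b}},\qquad
\theta_+=\frac{a(1-\alpha^{-b})+1-\alpha}{\alpha-\alpha^{-a}},\qquad
\Theta=\theta_-\theta_+,
\]
and let $\theta(t)=-\theta_-t$ for $t\le0$ and $\theta(t)=-\theta_+t$ for $t\ge0$.

\begin{hyp}
$\Rn$ has exactly one periodic point $f^\star$ in $\T$, and it is a fixed point. The operator $D\Rn(f^\star)$ has three eigenvalues $|\nu_1|\ge|\nu_2|>|\nu_3|>1$, and the rest of its spectrum lies in the disk of radius $1/2$. The unstable manifold of $f^\star$ is a Lipschitz graph over the whole three-parameter standard family.
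\end{hyp}

\begin{rig}
The limit $\kappa(f)=\lim\Theta^{-n}t_{2n}$ exists and is continuous on $\T$, and $t_n=\theta^n(\kappa(f))+O(1)$. For $f,\tilde f\in\T$ the following are equivalent:
\begin{enumerate}
\item $\kappa(f)=\kappa(\tilde f)$;
\item the conjugacy between the attractors extends to a $C^{1+\beta}$ diffeomorphism, for some $\beta>0$;
\item the conjugacy between the attractors is bi-Lipschitz.
\end{enumerate}
The level sets of $\kappa$ foliate $\T$ by $C^1$ submanifolds of codimension one. Every real value is taken exactly once on the unstable manifold. The set $\{\kappa=0\}$ is the stable manifold of $f^\star$, and on it $\Rn^nf\to f^\star$ in $C^3$, and exponentially fast in $C^2$.
\end{rig}

\begin{uni}
Let $f_s$, $s\in\R^2$, be a $C^1$ family that meets $\T$ transversally at $s=0$, and let $\kappa=\kappa(f_0)$. Let $I_n$ be the set of $s$ in a small fixed neighborhood of $0$ for which $f_s$ is $n$ times $(a,b)$--renormalizable. If $\kappa=0$, then $(\diam I_n)^{1/n}\to1/|\nu_2|$. If $\kappa\ne0$, then
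\[
\log\diam I_n=-\Omega_\pm|\theta^n(\kappa)|+O(n),
\]
where $\pm$ is the sign of $\theta^n(\kappa)$ and
\[
\Omega_+=1-\alpha^{-b-1}+\frac{1+\theta_+}{\Theta-1},\qquad
\Omega_-=1-\alpha^{-a-1}+\frac{1+\theta_-}{\Theta-1}.
\]
\end{uni}

Together these theorems prove the conjecture of \cite[\S1.1]{MW}. The open set of degenerating maps is $\{\kappa\neq0\}$. We understand the last item of the conjecture locally: a generic two-parameter family meets $\T$ transversally at isolated points, and $\kappa\ne0$ at each of them. We do not compute $N(\alpha)$, and we prove nothing about short types, for which \cite{W2} predicts other behavior.

Several ideas are borrowed. The flipping of the critical point, and the smallness of the return interval for maps of small distortion, were found in \cite{MW}; we derive sharper versions. Our way of differentiating $\Rn$ is a variant of the jump-out differentiability of Martens and Palmisano \cite{MP}; see also \cite{FMP}. Writing a hyperbolic map in cross form is a classical device, and solving for the critical values by pulling back is in the spirit of the Thurston algorithm used in \cite{W2}. Invariants of degenerate geometry that decide smooth conjugacy are known for other systems \cite{KvS,LM,MP}.

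\section{Preliminaries}\label{prelim}

In this section we choose coordinates, write renormalization in terms of inverse branches, and say in what sense it is differentiable.

\subsection{The space of Lorenz maps}

Let $\phi,\psi$ be increasing $C^3$ diffeomorphisms of $[0,1]$. Let $l,r>0$ with $l+r=1$, and let $0<x\le r$ and $0<y\le l$. Put $H_-(z)=\phi^{-1}(z+l)$ and $H_+(z)=\psi^{-1}(z+l)$, and write $H[z,w]=H(w)-H(z)$. These data define a map $f$ on $[-l,r]\setminus\{0\}$ whose left and right branches are the inverses of
\begin{equation}\label{FG}
F(z)=-l\Big(\frac{H_-[z,x]}{H_-[-l,x]}\Big)^{1/\alpha},\qquad
G(z)=r\Big(\frac{H_+[-y,z]}{H_+[-y,r]}\Big)^{1/\alpha}.
\end{equation}
Thus $f$ fixes $-l$ and $r$, and its critical values are $f(0^-)=x$ and $f(0^+)=-y$. Let $\M$ be the set of all such maps. Let $\Lo$ consist of those that have no other fixed points and for which $\phi$ and $\psi$ have non-positive Schwarzian derivative. Translating by $c=l$ gives the space of \cite{MW}. The \emph{standard family} is given by $\phi=\psi=\mathrm{id}$.

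With $\Nl=D\log D$, we use the coordinates
\[
\xi=(\xi_-,\xi_+)=\Big(\log\frac xr,\log\frac yl\Big),\quad t=\log\frac lr,\quad
\eta=(\eta_-,\eta_+)=(\Nl\phi^{-1},\Nl\psi^{-1}).
\]
Both $|\xi|$ and $\|\eta\|$ are supremum norms. The $C^3$ topology is given by $\|\eta\|+\|D\eta\|$, and the $C^2$ distance by $\|\eta\|$. Conjugation by $z\mapsto-z$ exchanges left and right, and it turns every statement below into its \emph{mirror}.

A diffeomorphism $H$ has non-negative Schwarzian derivative if and only if $(DH)^{-1/2}$ is concave. Such a map does not expand the hyperbolic metric. It is concave if its domain is a half-line $(z_0,\infty)$, and $|\Nl H|$ is at most $2$ divided by the distance to the boundary of the domain (the Koebe Lemma); see \cite{dMvS}. For $f\in\Lo$ this applies to $H_\pm$, $F$ and $G$.

\subsection{Renormalization}

A map $f\in\M$ is \emph{$(a,b)$--renormalizable} if there are $0<x'\le r'$ and $0<y'\le l'$ such that
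\begin{equation}\label{ren}
x=G^a(x'),\quad y=-F^b(-y'),\quad -l'=FG^a(-l'),\quad r'=GF^b(r'),
\end{equation}
and $C=[-l',r']$ lies strictly between $F(C)$ and $G(C)$. The first-return map to $C$ then has inverse branches $FG^a$ and $GF^b$. These have the form \eqref{FG}, with
\begin{equation}\label{Hnew}
H'_-=H_-\circ G^a,\qquad H'_+=H_+\circ F^b.
\end{equation}
Rescaling $C$ to unit length gives $\Rn f$, whose coordinates we denote by $(\xi',t',\eta')$. The lengths $l',r',x',y'$ are not rescaled.

If $f\in\Lo$, then $FG^a$ maps $[-y,x']$ into its interior and so contracts its hyperbolic metric. Hence its fixed point is unique and attracting. With the mirror statement, this shows that $C$ is unique, that its endpoints are repelling for $f$, and that $\Rn f\in\Lo$. The \emph{attractor} of an infinitely renormalizable map is the closure of the orbits of its critical values. The \emph{conjugacy} between two attractors of the same type is the one that matches these orbits.

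\subsection{Derivatives}

A \emph{path} is a one-parameter family in $\M$ in which $\xi$ and $t$ are $C^1$, and $\eta(z)$ is jointly $C^1$ in $z$ and the parameter. We write $\pd$ for differentiation along a path, so velocities lie in $E=\R^3\times C^0[0,1]^2$. A continuous map $\Phi$ is \emph{tame} if it sends paths to paths and acts on velocities by linear maps $D\Phi(f)$, where $D\Phi(f)v$ is jointly continuous in $f\in\M$ and $v\in E$. We use the same word when only some of the coordinates are involved.

Composing, inverting and rescaling diffeomorphisms are tame operations. So is solving a nondegenerate finite system of tame equations, by the implicit function theorem. A real valued tame function is $C^1$ on the Banach space of $C^3$ maps, because bounded sets in $C^3$ are precompact in $C^2$. In particular, it does not matter whether $\eta$ or $(\Nl\phi,\Nl\psi)$ is used as a chart.

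\begin{lemma}\label{dense}
If $f\in\Lo$ is twice renormalizable, then $\Rn$ is defined and tame near $f$ in $\M$, and $D\Rn(f):E\to E$ has dense range.
\end{lemma}

\begin{proof}
The first claim holds because the fixed points in \eqref{ren} are unique and hyperbolic, and $\xi'_\pm<0$. For the second, change $H_\pm$ affinely so that $F=-(-H_-)^{1/\alpha}$ and $G=H_+^{1/\alpha}$. Then $f$ is determined by the pair $H_\pm$. Perturb $H_-$ near $G^a(C)$ and $H_+$ near $F^b(C)$. This does not alter $G^a$ or $F^b$ near $C$, so by \eqref{Hnew} it realizes any small $C^3$ perturbation of $H'_\pm$. Every $C^2$ velocity of $H'_\pm$ can therefore be approximated.
\end{proof}

\section{Technical lemmas}\label{tech}

In this section we first show that renormalization makes distortion small, and then study maps of small distortion. Put $\lambda=\alpha^{-1/2}$. Until \S\ref{degen}, the letter $K$ and the constants implied by $O$ and $\asymp$ depend only on $\alpha$.

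\subsection{Creating Koebe space}

Let $f\in\Lo$ be infinitely renormalizable. An index $n$ refers to the $n$-th first-return map, without rescaling. Fix $n\ge1$, drop the index, and put $X=x_{n-1}$. By \eqref{Hnew}, the maps $H_\pm$ extend to $(-y_{n-1},X)$ with non-negative Schwarzian derivative, and $G$ maps $(-y,X)$ into $(0,X)$. The following lemma converts space on the right at one level into more space on the left at the next.

\begin{spacelemma}
For every $M$ there exists $N$ such that, if $a\ge N$ and $x'\le y$, then
\[
\log\frac y{l'}\ge M\sigma,\qquad\text{where }\ \sigma=\min\Big\{\log\frac Xx,\ \max\Big(1,\log\frac yx\Big)\Big\}.
\]
\end{spacelemma}

\begin{proof}
Let $\zeta(z)=z/(X-z)$. The maps $H_\pm\zeta^{-1}$ and $\zeta G\zeta^{-1}$ are defined on half-lines, so they are concave. The intervals $J_k=G^k[-l',x']$, $1\le k\le a$, are disjoint and ordered from left to right, and $J_a$ ends at $x$. Let $\ell_k$ be the length of $\log\zeta(J_k)$. Concavity and $G(0)>0$ show that $\ell_k$ is non-increasing. Put $\rho=l'/y$. Since $y>|F(0)|$,
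\begin{equation}\label{rho}
\rho^\alpha\le\frac{H_-[G^a(-l'),x]}{H_-[0,x]}\le1-e^{-\ell_a}.
\end{equation}
Let $h=\lfloor a/2\rfloor$ and $\vartheta=1-\lambda$. There are two cases.

Suppose that $J_h\not\subset(0,\vartheta X]$. Then $J_{h+1},\dots,J_a\subset[\vartheta X,x]$. With $s=x/X\in[\vartheta,1)$, this gives $\ell_a\le-(K/a)\log(1-s)$. The function $\log(1-s^{\alpha M})/\log(1-s)$ has a positive infimum on $[\vartheta,1)$. So for large $a$ we have $e^{-\ell_a}\ge1-s^{\alpha M}$, and \eqref{rho} gives $\rho\le s^M\le e^{-M\sigma}$.

Suppose that $J_h\subset(0,\vartheta X]$. Wherever $G(z)\le\vartheta X$, concavity of $H_+\zeta^{-1}$ gives
\begin{equation}\label{contr}
D\log\zeta(G(z))=\frac{X}{X-G(z)}\,\frac{DH_+(z)}{\alpha H_+[-y,z]}\le\frac{\lambda\,D\zeta(z)}{\zeta(z)-\zeta(-y)}.
\end{equation}
For $0<z\le x$ we have
\[
\frac{\zeta(z)}{\zeta(z)-\zeta(-y)}=\frac{z(X+y)}{X(z+y)}\le\min\Big\{1,\frac xX+\frac xy\Big\}.
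\]
Considering $\sigma\le2$ and $\sigma>2$ separately, we get $\ell_{k+1}\le e^{-(1+\sigma)/K}\ell_k$ for $1\le k<h$.

If $y\ge X$, then $\zeta(-y)\le-1/2$, and integrating \eqref{contr} over $J_1$ gives $\ell_2\le K$. If $y\le X$, we integrate over $[-l',x']$ and use $x'\le\min\{y,\vartheta X\}$ to get
\[
\ell_2\le\ell_1\le\log\frac{(x'+y)(X+l')}{(y-l')(X-x')}\le K-\log(1-\rho).
\]
Put $u=-\log(1-\rho^\alpha)$ and note that $-\log(1-\rho)\le u+\log\alpha$. In both cases \eqref{rho} yields $u\le e^{-(h-2)(1+\sigma)/K}(K+u)$. For large $a$ it follows that $\rho^\alpha\le u\le e^{-\alpha M\sigma}$.
\end{proof}

\begin{bounds}
For every $\delta>0$ there exists $N$ with the following property. If $f\in\Lo$ is infinitely renormalizable with types $a_n,b_n\ge N$, then $\|\eta(\Rn^nf)\|\le\delta$ for all large $n$.
\end{bounds}

\begin{remark}
It is shown in \cite[\S4]{MW} that a map with long monotone types has no wandering intervals, provided that some renormalization has small nonlinearity. That proviso can now be dropped, so $\T$ is a single topological class. We will not use this.
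\end{remark}

\begin{proof}
Take $M\ge2$ large. Call $n$ \emph{good} if $\max\{x_{n+1},y_{n+1}\}\le\min\{x_n,y_n\}$. If $x_n\le y_n\le x_{n-1}$, then $\sigma\ge\log(y_n/x_n)$, so the Space Lemma gives $y_{n+1}\le x_n$ and $n$ is good. Together with the mirror, this shows that the successor of a good $n$ is good.

Suppose that no $n\ge1$ is good, and say $x_1\le y_1$. By induction $y_{n+1}>x_n$ for all $n\ge1$. Then $\sigma=\log(x_{n-1}/x_n)$ for $n\ge2$, and so
\[
x_n<y_{n+1}\le y_2(x_n/x_1)^M.
\]
Hence $x_n,y_n\ge\gamma$ for some $\gamma>0$. The iterates of $[-l_n,0)$ before its return are disjoint and avoid $(-\gamma,\gamma)$. So the left branch of the $n$-th return map has uniformly bounded distortion on $[-l_n,-\gamma/2]$. It maps $[-l_n,-l_{n+1}]$, whose length tends to zero, over $[-\gamma,0]$. Its derivative therefore tends to infinity on all of $[-\gamma,-\gamma/2]$, which is absurd.

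Thus all large $n$ are good, and both the lemma and its mirror apply to them. The number $\Delta_n=\min\{\log(x_{n-1}/x_n),\log(y_{n-1}/y_n)\}>0$ satisfies $\Delta_{n+1}\ge M\min\{\Delta_n,1\}$, so eventually $\Delta_n\ge1$. At such a level, say $x\le y$. Since $y\le X$, the lemma gives $\log(y/l')\ge M\max\{1,\log(y/x)\}$, and the mirror gives $\log(x/r')\ge M$. Hence $l',r'\le e^{1-M}\min\{x,y\}$. As $H'_\pm$ extend to $(-y,x)$, the Koebe Lemma finishes the proof.
\end{proof}

\subsection{Maps of small distortion}

From now on $\delta=\delta(\alpha)$ is small, $N$ is large, and $a,b\ge N$. No Schwarzian condition is assumed. We write $\eps$ for quantities that tend to zero as $N\to\infty$, uniformly in $a$ and $b$. Put
\[
\mu=\lambda^{1/(2\alpha)},\quad p=a+b,\quad m=lr,\quad \B=\{\eta:\|\eta\|<\delta,\ \|D\eta\|<\delta\}.
\]
Let $\langle z,w\rangle$ be the logarithm of the mean of $DH_+/DH_+(-l)$ over $[z,w]$, and write $z_k=G^k(z)$. If $\|\eta\|\le\delta$, then
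\begin{equation}\label{DG}
DG(z)=\frac{G(z)}{\alpha(z+y)}\,e^{\langle z,z\rangle-\langle-y,z\rangle}\le\frac{\lambda G(z)}{z+y}.
\end{equation}
Integrating, we get for $-y<z<w\le r$ and $k\geq1$ that
\begin{equation}\label{logc}
\log\frac{w_k}{z_k}\le\lambda^k\log\frac{w+y}{z+y}.
\end{equation}
In particular, the endpoints are repelling and there are no other fixed points.

\begin{lemma}\label{orb}
Let $\|\eta\|\le\delta$, $y\ge l\sqrt r/2$ and $-y/2\le z\le r$. Then
\begin{gather}
\frac{DG^k(z)}{z_k+y}\le\frac{2\lambda^k}y,\qquad \frac{DG^a(z)}{z_a}\le\frac{K\lambda^ar^{2\alpha}}y,\label{o1}\\
|\Nl G^k|,\ |\Nl(H_-G^a)|\le\frac Km,\qquad |D\Nl(H_-G^a)|\le\frac{K(1+\|D\eta\|)}{m^2}.\label{o2}
\end{gather}
If also $0<l',x'\le y/2$ and $x'\le r$, then
\begin{equation}\label{o3}
l\Big(\frac{H_-[G^a(-l'),G^a(x')]}{H_-[-l,G^a(x')]}\Big)^{1/\alpha}\le\mu^arm.
\end{equation}
\end{lemma}

\begin{proof}
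By \eqref{DG}, $DG^k(z)\le\lambda^k\frac{z_k}{z+y}\prod_{j=1}^{k-1}\frac{z_j}{z_j+y}$. Each factor of the product is at most $r/(r+y)\le\min\{1,2\sqrt r\}$. This gives \eqref{o1}. The chain rule gives
\begin{equation}\label{Nsum}
\Nl(H_-G^a)(z)=\sum_{k=0}^a\frac{DG^k(z)}{z_k+y}\,b_k,
\end{equation}
where $b_a=(z_a+y)\eta_-(z_a+l)$ and, for $k<a$,
\[
b_k=(z_k+y)\eta_+(z_k+l)-(1-1/\alpha)e^{\langle z_k,z_k\rangle-\langle-y,z_k\rangle}.
\]
The partial sums are the $\Nl G^k$. We have $y\ge m/2$, $|b_k|\le K$ and $|Db_k|\le K(1+\|D\eta\|)DG^k$, so \eqref{o2} follows from \eqref{o1}. Finally, \eqref{o1} bounds the fraction in \eqref{o3} by $K\lambda^ar^{2\alpha}$.
\end{proof}

The next lemma locates the return interval for every position of the critical point.

\begin{lemma}[Size of $C$]\label{size}
If $\|\eta\|\le\delta$ and $f$ is renormalizable, then
\begin{equation}\label{box}
r\sqrt l/2\le x\le r,\quad l\sqrt r/2\le y\le l,\quad 0<l'\le\mu^arm,\quad 0<r'\le\mu^blm.
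\end{equation}
Moreover, $\|\eta'\|\le K\mu^N$ and $\|D\eta'\|\le K\mu^N(1+\|D\eta\|)$. If $\eta$ ranges over a compact subset of $\B$, then the $\eta$--coordinates of all successive renormalizations lie in a compact subset of $\B$.
\end{lemma}

\begin{proof}
Since $x>G^a(0)$, \eqref{logc} and its mirror give $\log(r/x)\le\frac12\log(1+r/y)$ and $\log(l/y)\le\frac12\log(1+l/x)$. Say $x\ge y$. The second inequality gives $y\ge l/2$, and then the first gives $x\ge r\sqrt{l/2}$. This proves the bounds on $x$ and $y$.

Next, say $l'\ge r'$, and put $\rho=l'/y$. The first inequality of \eqref{rho} still holds, and $D\log H_-[0,z]\le2/z$. So \eqref{logc} gives
\[
-\log(1-\rho^\alpha)\le2\log\frac{x}{G^a(-l')}\le2\lambda^a\log\frac2{1-\rho}.
\]
As in the Space Lemma, this forces $\rho^\alpha\le K\lambda^a$. Now \eqref{o3} applies and bounds $l'$. Then $r'\le l'\le x/2$, so its mirror applies and bounds $r'$.

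The bounds on $\eta'$ follow from \eqref{o2} and $|C|\le K\mu^Nm$. For $\eta\in\B$, differentiate \eqref{Nsum}. This writes $D\eta'_-$ as a function with Lipschitz constant at most $K$, plus the terms $(|C|DG^k)^2D\eta_\pm(z_k+l)$. Their coefficients have sum at most $\eps$. Hence a modulus of continuity $\varpi(h)$ for $D\eta$ gives the modulus $\frac12\varpi(h)+Kh$ for $D\eta'$, and the last claim follows from the Arzel\`a--Ascoli Theorem.
\end{proof}

It follows that for these maps, too, $C$ is unique and has repelling endpoints, so that $\Rn$ is tame. By the Real Bounds, every infinitely renormalizable map in $\Lo$ with types $a_n,b_n\ge N$ has $\eta(\Rn^nf)\in\B$ for all large $n$.

\section{Derivative estimates}\label{deriv}

In this section we prescribe the critical values of $\Rn f$ and solve for those of $f$. We begin with the motion of a backward orbit. Put $\pi_+=y/(r+y)$ and $\pi_-=x/(l+x)$. Under \eqref{box} we have $l/3\le\pi_+\le l$ and $r/3\le\pi_-\le r$.

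\begin{lemma}\label{var}
Consider a path with $\eta\in\B$ and $y\ge l\sqrt r/2$. Hold $z\in[-y/2,r)$ fixed and put $U=|\pd t|+|\pd\xi_+|$. Then for $k\ge1$,
\begin{gather}
|\pd\log(z_k/r)|\le K(\lambda^kU+\|\pd\eta\|),\label{v1}\\
\pd\log DG^k(z)=-k\pi_+(\pd t+\pd\xi_+)+O\big((1+k\delta l)U+k\|\pd\eta\|\big),\label{v2}\\
|\pd\Nl(H_-G^a)(z)|\le K(U+\|\pd\eta\|)/m.\label{v3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\chi_k=\pd\log(z_k/r)$, $\pi_k=y/(z_k+y)$ and $s_k=\log\frac{r+y}{z_k+y}$. By \eqref{logc}, $s_k\le\log(r/z_k)\le\lambda^ks_0$ for $k\ge1$, and $s_0\le\log(6/l)$. Hence $l(r-z_k)\le K\lambda^k$, and
\[
0\le\pi_k-\pi_+=\pi_0e^{s_k-s_0}(1-e^{-s_k})\le2e^{-(1-\lambda)s_0}\lambda^ks_0\le K\lambda^k.
\]
We differentiate the identity
\[
\alpha\log\frac{z_{k+1}}r=\log\frac{z_k+y}{r+y}-\big(\langle-y,r\rangle-\langle-y,z_k\rangle\big).
\]
For $k=0$ this gives $|\chi_1|\le K(U+\|\pd\eta\|)$. For $k\ge1$, the first term on the right has derivative $(1-\pi_k)\chi_k+(\pi_k-\pi_+)(\pd t+\pd\xi_+)$. As a function of $z+l$ and $w+l$, the quantity $\langle z,w\rangle$ has first and second derivatives $O(\delta)$. Also $r+l=1$ and $|\pd l|,|\pd y|\le lU$. So the derivative of the bracket is
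\[
O\big(\|\pd\eta\|+\delta|\chi_k|+\delta(r-z_k)lU\big).
\]
Thus $\alpha|\chi_{k+1}|\le(1+K\delta)|\chi_k|+K(\lambda^kU+\|\pd\eta\|)$, and \eqref{v1} follows for small $\delta$.

By \eqref{DG},
\[
\log\frac{DG^k(z)}{z_k+y}=-k\log\alpha-\log(z+y)+\sum_{j=1}^k\log(1-\pi_j)+\sum_{j=0}^{k-1}\big(\langle z_j,z_j\rangle-\langle-y,z_j\rangle\big).
\]
Here $\pd\log(1-\pi_j)=\pi_j(\chi_j-\pd t-\pd\xi_+)$. The $j$-th term of the last sum has derivative $O(\|\pd\eta\|+\delta lU+|\chi_j|)$, where $\chi_j$ is absent for $j=0$. Summing gives \eqref{v2}. It also shows that the $k$-th term of \eqref{Nsum} has derivative $O((k+1)\lambda^k(U+\|\pd\eta\|)/m)$, which proves \eqref{v3}.
\end{proof}

Put $\Lambda=al+br$ and $\omega=a\mu^ar+b\mu^bl$. Since $p/b\le a+1$ and $p/a\le b+1$,
\begin{equation}\label{omega}
N\le\Lambda\le p,\qquad p\,\omega\le\eps\Lambda.
\end{equation}
The following proposition is the basis for everything that follows.

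\begin{proposition}[Cross form]\label{cross}
For every $t\in\R$, $\eta\in\B$ and $\xi'\in(-\infty,0]^2$ there is exactly one $\xi$ such that $f=(\xi,t,\eta)$ is renormalizable and $\xi(\Rn f)=\xi'$. The map $(\xi',t,\eta)\mapsto(\xi,t',\eta')$ is tame, and
\begin{align}
|\pd\xi_-|&\le K(\mu^a|\pd t|+\|\pd\eta\|+\mu^p|\pd\xi'|)\quad\text{and its mirror},\label{e1}\\
\pd t'&=-\Lambda_*\pd t+O(p\|\pd\eta\|+|\pd\xi'|),\quad\text{where }\Lambda_*\asymp\Lambda,\label{e2}\\
\|\pd\eta'\|&\le K\big(\omega(|\pd t|+\|\pd\eta\|)+\mu^b|\pd\xi'_-|+\mu^a|\pd\xi'_+|\big).\label{e3}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed point problem.}
The unknowns $(\xi,\log l',\log r')$ range over the closed convex set \eqref{box}. Put $x'=e^{\xi'_-}r'$ and $y'=e^{\xi'_+}l'$. Define $\hat x=G^a(x')$, let $\hat l'$ be the left side of \eqref{o3}, and define $\hat y$ and $\hat r'$ symmetrically. The new values again satisfy \eqref{box}, by \eqref{o3} and because $\log(r/\hat x)\le\lambda^a\log(3/l)$.

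A fixed point solves \eqref{ren}. It also has $G(-l')\ge m/6>r'$, by \eqref{logc}, and symmetrically on the left. With Lemma \ref{size}, this shows that the fixed points are exactly the maps we seek.

Now let all variables move. Put
\begin{gather*}
L=\pd\log l',\quad R=\pd\log r',\quad \sigma_-=\frac{x'}{l'+x'},\quad\sigma_+=\frac{y'}{r'+y'},\\
W=(|\pd l'|+|\pd r'|+|\pd x'|+|\pd y'|)/m\le K\mu^N(|L|+|R|+|\pd\xi'|).
\end{gather*}
By \eqref{v1},
\begin{equation}\label{V1}
\pd\hat\xi_-=\frac{DG^a(x')}{\hat x}\,\pd x'+O\big(\lambda^a(|\pd t|+|\pd\xi_+|)+\|\pd\eta\|\big).
\end{equation}
By \eqref{o1} and \eqref{box}, the first term is $O(\lambda^a\mu^b(|R|+|\pd\xi'|))$. Next,
\begin{equation}\label{V2}
\begin{split}
\alpha\hat L={}&(1-\sigma_-)L+\sigma_-(R+\pd\xi'_-)-a\pi_+\pd t\\
&+O\big((1+a\delta l)|\pd t|+(1+al)|\pd\xi|+a\|\pd\eta\|+W\big).
\end{split}
\end{equation}
To see this, write the numerator in \eqref{o3} as $l'+x'$ times the mean of $(DH_-\circ G^a)DG^a$ over $[-l',x']$. The factor $l'+x'$ gives the first two terms, and \eqref{v2} gives the third. The motion of the points of integration costs $O(W)$, by \eqref{o2}. The remaining factors contribute $O(|\pd t|+|\pd\xi|+\|\pd\eta\|+W)$.

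When $t,\eta,\xi'$ are fixed, these formulas and their mirrors show that the map contracts the norm $\max\{|L|,|R|,p^2|\pd\xi|\}$ by the factor $1/\alpha+\eps$. This gives existence, uniqueness and tameness.

\emph{Step 2: the estimates.}
Remove the hats and put $V=|\pd t|+\|\pd\eta\|$. From \eqref{V2} and its mirror, $|L|+|R|\le K(pV+p|\pd\xi|+|\pd\xi'|)$. Insert this in \eqref{V1} and use $p\lambda^a\mu^b\le K\mu^a$. We obtain \eqref{e1} with an extra term $K\mu^a|\pd\xi|$, which is absorbed by using the mirror. In particular
\[
|\pd t'|\le|L|+|R|\le K(pV+|\pd\xi'|).
\]

Since $\pd t'=L-R$, formula \eqref{V2} gives
\[
(\alpha-1)L=\sigma_-(\pd\xi'_--\pd t')+O\big(a(V+|\pd\xi|)+W\big).
\]
Multiply this by $l'$ and its mirror by $r'$. Both $l'\sigma_-$ and $r'\sigma_+$ are at most $\min\{l',r'\}$, and $p\min\{l',r'\}\le al'+br'\le m\omega$. Hence
\begin{equation}\label{W}
W\le K(\omega V+\mu^b|\pd\xi'_-|+\mu^a|\pd\xi'_+|).
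\end{equation}
We have $\eta'_-(s)=|C|\,\Nl(H_-G^a)(-l'+s|C|)$ and $|C|\le m\omega$. So \eqref{o2} and \eqref{v3} give $\|\pd\eta'\|\le K(W+\omega V+\omega|\pd\xi|)$, and \eqref{e3} follows.

Finally, subtract the mirror of \eqref{V2} from \eqref{V2}, and use \eqref{e1} and \eqref{W}:
\[
(\alpha-1+\sigma_-+\sigma_+)\pd t'=-(a\pi_++b\pi_-)\pd t+O\big((\delta+\eps)\Lambda|\pd t|+p\|\pd\eta\|+|\pd\xi'|\big).
\]
As $\Lambda/3\le a\pi_++b\pi_-\le\Lambda$, this proves \eqref{e2} when $\delta$ is small.
\end{proof}

We record one more consequence of \eqref{V1}. If two renormalizable maps have the same $t$ and the same $\eta\in\B$, then their differences satisfy
\begin{equation}\label{FD}
\Delta\xi_-=A_-\Delta x'+O(\eps|\Delta\xi_+|),\qquad \Delta\xi_+=A_+\Delta y'+O(\eps|\Delta\xi_-|).
\end{equation}
Here $A_-$ is a value of $DG^a/G^a$, and $A_+$ is a value of $DF^b/|F^b|$, at points $|z|\le\mu^Nm$. By \eqref{o1}, it follows that $|\Delta\xi|\le1$.

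\section{Invariant manifolds}\label{inv}

In this section we use a graph transform twice, first for the topological class and then for the stable leaves inside it. We also construct the fixed point and its unstable manifold.

\subsection{The graph transform}

Consider a sequence of tame maps $(v,w)\mapsto(v',w')$, where $v$ lies in a finite-dimensional closed convex set and $w$ lies in $\B$ or in $\R\times\B$. Suppose that each is given by an everywhere defined tame map $(v',w)\mapsto(v,w')$ with
\begin{equation}\label{gt}
|\pd v|\le\eps(|\pd w|+|\pd v'|/P),\qquad|\pd w'|\le P|\pd w|+K|\pd v'|.
\end{equation}
Here $K\ge1$ and $\eps\le1/(8K)$ are fixed, and $P\ge1$ may depend on the map. A graph $v=\gamma(w)$ is \emph{admissible} if $\gamma$ is tame and $2\eps$--Lipschitz. The \emph{defect} of a point with respect to it is $e=v-\gamma(w)$.

\begin{lemma}\label{graph}
The preimage of an admissible graph is admissible, and defects with respect to the two graphs satisfy $|e|\le2\eps|e'|/P$. Suppose that an admissible graph is given at each time $n$, and that their preimages at each fixed time converge uniformly as $n\to\infty$. Then the limits are admissible. Their tangent vectors are exactly the vectors whose iterates all lie in the cone $|\pd v|\le2\eps|\pd w|$.
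\end{lemma}

\begin{proof}
For fixed $w$, the equation $v'=\gamma(w')$ is a contraction in $v'$, so the preimage is a tame graph. If the image of a vector lies in the cone, then \eqref{gt} gives
\begin{equation}\label{growth}
|\pd v'|\le4\eps P|\pd w|,\quad|\pd w'|\le2P|\pd w|,\quad|\pd v|\le2\eps|\pd w|.
\end{equation}
For fixed $w$, a change $\Delta v'$ changes $\gamma(w')$ by at most $2K\eps|\Delta v'|$. Hence $|\Delta v'|\le2|e'|$, which gives the defect estimate.

The same statements hold for the derivatives along an orbit. Take a vector whose iterates all lie in the cone. By \eqref{growth}, its defect with respect to the preimage of the plane $\pd v=0$ at time $n$ is at most $(4\eps)^n|\pd w|$. So $\pd w$ determines such a vector.

Let $\gamma_n$ be the $n$-th preimage at time zero. Let $w_n\to w$, and let $u_n\to u$ be velocities. The first $n$ iterates of $(D\gamma_n(w_n)u_n,u_n)$ lie in the cone. By joint continuity, all iterates of any limit of these vectors lie in the cone. Therefore $D\gamma_n(w_n)u_n$ converges, to a limit that depends only on $(w,u)$. Convergence along all such sequences implies that the limit is jointly continuous, and that convergence is uniform along compact paths. So the limit is the derivative of $\lim\gamma_n$.
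\end{proof}

\subsection{The topological class}

\begin{proof}[Proof of the Manifold Theorem]
Take $v=\xi$ and $w=(t,\eta)$, with $|\pd w|=|\pd t|+N\|\pd\eta\|$. Proposition \ref{cross} gives \eqref{gt} with $P=p^2$. By \eqref{FD}, the preimages of any two admissible graphs are within distance $1$ of each other. So the preimages of $\xi=0$ converge uniformly to admissible graphs, each mapped into the next.

Let $\xi=\Gamma(t,\eta)$ be the graph at time zero and put $e=\xi-\Gamma(t,\eta)$. The points of this graph are infinitely renormalizable, and those with $\eta=0$ lie in $\Lo$. Conversely, an infinitely renormalizable map with $\eta\in\B$ has defect at most $1$ at all times, by \eqref{FD}. Hence it has $e=0$.

Let $f\in\Lo$ be any map of the given type, and choose $n$ with $\eta(\Rn^nf)\in\B$. Near $f$, the class is the zero set of $e\circ\Rn^n$, with $e$ taken at time $n$. This map is tame, hence $C^1$, and its derivative is onto $\R^2$ by Lemma \ref{dense}.
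\end{proof}

From now on the type is stationary, and $\T_0$ denotes the graph of $\Gamma$ over $\R\times\B$. To treat all ratios $a/b$ at once, we use the norms
\[
|\pd\xi|_*=p\max\{|\pd\xi_-|/b,\ |\pd\xi_+|/a\},\qquad|\pd\eta|_*=p\|\pd\eta\|.
\]
By \eqref{omega}, Proposition \ref{cross} becomes
\begin{equation}\label{star}
\begin{aligned}
|\pd\xi|_*&\le\eps(|\pd t|+|\pd\eta|_*+p^{-2}|\pd\xi'|),\\
\pd t'&=-\Lambda_*\pd t+O(|\pd\eta|_*+|\pd\xi'|_*),\\
|\pd\eta'|_*&\le\eps(\Lambda|\pd t|+|\pd\eta|_*+|\pd\xi'|_*).
\end{aligned}
\end{equation}
For fixed $\eta$ and $\xi'$, the map $t\mapsto t'$ is therefore a diffeomorphism of $\R$. Solving for $t$, we obtain an $\eps$--Lipschitz map
\[
\Xi:(\xi',t',\eta)\mapsto(\xi,t,\eta').
\]
On $\T_0$, the first line of \eqref{star} and \eqref{growth} give $|\pd\xi|_*\le\eps(|\pd t|+|\pd\eta|_*)$. Applying this to $\Rn f$, we see that on $\T_0$ the last two lines of \eqref{star} hold without the $\xi'$ terms, for a new $\Lambda_*\asymp\Lambda$. So $\Rn|\T_0$ has an $\eps$--Lipschitz cross form $\Xi_0:(t',\eta)\mapsto(t,\eta')$.

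\begin{proposition}[Stable leaves]\label{leaves}
Through each $f\in\T_0$ passes an admissible graph $t=\tau_f(\eta)$ in $\T_0$, its \emph{leaf}. If $\tilde f$ lies on it, then the $C^2$ distance between $\Rn^nf$ and $\Rn^n\tilde f$ is $O(p\,\eps^n)$. If $\tilde f\in\T_0$ does not lie on it, then $|t_n-\tilde t_n|\to\infty$. The tangent spaces of the leaves depend continuously on the point of $\T_0$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{graph} to $\Xi_0$, with $v=t$, $w=\eta$ and $P=1$. At time $n$ take the constant graph $t=t_n$. The preimages pass through the orbit of $f$, and they converge uniformly because $\B$ is bounded. Along the limit graphs $|\pd\eta'|_*\le\eps|\pd\eta|_*$, whereas a nonzero defect grows exponentially. Continuity of the tangent spaces follows from their description by cones, as in the proof of Lemma \ref{graph}.
\end{proof}

\subsection{The fixed point}

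The next proposition contains the Hyperbolicity Theorem, except for uniqueness. The \emph{unstable manifold} is the set of maps that have a backward orbit converging to $f^\star$.

\begin{proposition}\label{fix}
There is a fixed point $f^\star\in\T_0\cap\Lo$, and its spectrum and unstable manifold are as in the Hyperbolicity Theorem. The unstable manifold meets each leaf exactly once.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the set of $\eta$ with $\|\eta\|,\|D\eta\|\le\delta/2$ for which $\phi^{-1}$ and $\psi^{-1}$ extend univalently to $(\mathbb C\setminus\R)\cup(-1,2)$. It contains $0$, and it is compact in $\B$ by Koebe's distortion theorem. These extensions preserve the upper half-plane, so their Schwarzian derivative is non-negative on the real line. Hence maps with $\eta\in\mathcal K$ lie in $\Lo$. Moreover, $F$ and $G$ map the upper half-plane univalently into itself, so $\eta\in\mathcal K$ implies $\eta'\in\mathcal K$ by \eqref{Hnew} and Lemma \ref{size}. Thus $\Xi$ is a contraction of $(-\infty,0]^2\times\R\times\mathcal K$. Its fixed point is $f^\star$.

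Let $E^s\subset E^c\subset E$ be the tangent spaces at $f^\star$ of its leaf and of $\T_0$. They are invariant and have codimensions three and two. On $E^s$, the operator $D\Rn(f^\star)$ has norm at most $\eps$. On $E^c/E^s$, it is multiplication by $\nu_3=-\Lambda_*+O(\eps\Lambda)$. On $E/E^c$, its inverse has norm at most $2\eps/p^2$, by the defect estimate. This proves the claim about the spectrum.

Write $u=(\xi,t)$. A backward orbit $(u_k,\eta_k)_{k\le0}$ with $\eta_k\in\B$ is a solution of $(u_{k-1},\eta_k)=\Xi(u_k,\eta_{k-1})$. For given $u_0$, this is a fixed point equation for an $\eps$--contraction on bounded sequences. So it has at most one bounded solution.

The contraction preserves the complete set of sequences with $\eta_k\in\mathcal K$ whose $k$-th term is within $2^k|u_0-u^\star|$ of $f^\star$, in the norms of \eqref{star}. Hence a solution exists. It converges to $f^\star$, and its $\eta_0$ is an $\eps$--Lipschitz function of $u_0$. Conversely, a backward orbit that converges to $f^\star$ has $\eta_k\in\B$ for very negative $k$, and so for all $k$ by Lemma \ref{size}.

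The same argument for $\Xi_0$ shows that the unstable manifold meets $\T_0$ in an $\eps$--Lipschitz graph over $t\in\R$. Such a graph crosses each leaf once.
\end{proof}

\section{Degeneration}\label{degen}

In this section we compute $\Rn$ as the critical point approaches the boundary, and we construct $\kappa$. Constants may now depend on $a$ and $b$, except in terms $O(\eps)$. The exponent $\beta>0$ may decrease from line to line.

\begin{lemma}\label{asym}
On $\T_0$ we have $t'=\theta(t)+O(1)$. There are constants $k_\pm$ such that, along any orbit in $\T_0$ with $|t_n|\to\infty$,
\begin{equation}\label{trec}
t_{n+1}=\theta(t_n)+k_\pm+O(e^{-\beta|t_n|}),\qquad\pm=\operatorname{sign}t_n.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, and because $t'$ is Lipschitz on $\T_0$, it suffices to let $t\to-\infty$. At first $f$ may be any renormalizable map with $\eta\in\B$. Write $A\simeq B$ for $A/B=1+O(l^\beta)$, and put
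\[
q=\alpha^{-a},\quad\bar q=\alpha^{-b},\quad g=D\psi^{-1}(0),\quad g_k=g^{1/\alpha+\dots+1/\alpha^k}.
\]
We have $\log(l/y)\le\log(1+l/x)=O(\sqrt l)$, so $y\simeq l$. By \eqref{FG}, $G(z)\simeq(g(z+y))^{1/\alpha}$ whenever $z=O(l^\beta)$. Iterating and using \eqref{DG}, we get for $|z|\le l/4$ and $1\le k\le a$
\begin{equation}\label{A1}
G^k(z)\simeq g_k(z+l)^{\alpha^{-k}},\qquad DG^k(z)\simeq\frac{G^k(z)}{\alpha^k(z+l)},\qquad x\simeq g_al^q.
\end{equation}
The last relation uses $x'\le l^2$. On the left, the mirror of \eqref{DG} gives, for $1\le k\le b$,
\begin{equation}\label{A2}
DF^k(z)\simeq(l/\alpha x)^k,\qquad F^k(z)+l\simeq(l/\alpha x)^k(z+l).
\end{equation}

The equation for $l'$ in \eqref{ren} now reads $(l'/l)^\alpha\simeq(1+x'/l)^q-(1-l'/l)^q$. The right side is at least $ql'/l$. So $l'\asymp l$, and $x'$ can be neglected. On $(0,\mu^a]$, the function $\log((1-(1-\rho)^q)/\rho^\alpha)$ has derivative at most $1/(1-\rho)-\alpha<0$ with respect to $\log\rho$. If $\rho$ is its zero, we obtain the first of the relations
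\begin{equation}\label{A3}
l'\simeq\rho l,\qquad (r')^\alpha\simeq g\Pi(r'+y'),\qquad\text{where }\Pi=(l/\alpha x)^b\asymp l^{b(1-q)}.
\end{equation}
The second is the equation for $r'$. On $C$, the derivative $DH'_-$ is $\simeq$ a multiple of $(z+l)^{q-1}$, and $DH'_+$ is $\simeq$ a constant. So $\log D(\phi')^{-1}$ and $\log D(\psi')^{-1}$ are within $O(l^\beta)$ of functions that do not depend on $f$.

Now let $f\in\T_0$. Since $r'/l'=O(l)$, the mirror of \eqref{A1} applies to $\Rn f$ and gives
\begin{equation}\label{A4}
y'\simeq\bar g\,l'(r'/l')^{\bar q}.
\end{equation}
By the previous paragraph, $\bar g$ can be taken independent of $f$. Hence $r'+y'\simeq y'$. Substituting $r'=l'e^{-t'}$ and $l\simeq e^t$ in \eqref{A3} gives
\[
(\alpha-\bar q)t'=-\big(b(1-q)+1-\alpha\big)t+k_0+k_1\log g+O(l^\beta),
\]
with constants $k_0$ and $k_1$. This proves the first claim. Along an orbit with $|t_n|\to\infty$ the signs alternate and $|t_{n-1}|\asymp|t_n|$. By the mirror of the previous paragraph, $g$ at time $n$ is within $O(e^{-\beta|t_{n-1}|})$ of a constant. This gives \eqref{trec}.
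\end{proof}

Since $\theta^{-1}$ is a contraction, $\theta^{-n}(t_n)$ converges uniformly on $\T_0$. The limit $\kappa$ is continuous and satisfies $\kappa=t+O(1)$ and $\kappa\circ\Rn=\theta\circ\kappa$. Therefore $t_n=\theta^n(\kappa)+O(1)$. As $\theta^2(t)=\Theta t$, this is the invariant of the introduction.

Two maps have the same $\kappa$ if and only if $t_n-\tilde t_n$ is bounded. So the level sets of $\kappa$ in $\T_0$ are the leaves of Proposition \ref{leaves}, and every real value is taken. The leaf $\kappa=0$ is that of $f^\star$. Orbits on it converge to $f^\star$ exponentially in $C^2$, and hence in $C^3$ by the compactness in Lemma \ref{size}.

Every map in $\T$ has a neighborhood in $\T$ that some $\Rn^n$ sends into $\T_0$. Thus $\kappa$ extends continuously to $\T$. By Lemma \ref{dense}, $\Rn^n$ is transversal to the leaves. So the level sets of $\kappa$ are $C^1$ hypersurfaces in $\T$ with continuously varying tangent spaces. On short transversal curves $\kappa$ is strictly monotone, so the level sets form a foliation. Finally, a periodic point has $\kappa=0$ and so equals $f^\star$.

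This completes the proof of the Hyperbolicity Theorem. Of the Rigidity Theorem, only the equivalence of (1)--(3) remains.

\section{Applications}

In this section we pass from the dynamics of $\Rn$ to geometry, first in phase space and then in parameter space. Constants may also depend on the maps and families involved.

\subsection{Rigidity}

\begin{proof}[Proof of the Rigidity Theorem]
Clearly (2) implies (3). Assume (3). The conjugacy matches the points $-y_n$, $0$ and $x_n$, so $\log(y_n/x_n)-\log(\tilde y_n/\tilde x_n)$ is bounded. By \eqref{A1} and its mirror, $\log(y_n/x_n)$ is $(1-\alpha^{-a})t_n+O(1)$ for $t_n\le0$, and $(1-\alpha^{-b})t_n+O(1)$ for $t_n\ge0$. Hence $t_n-\tilde t_n$ is bounded, which is (1).

Assume (1). Let $B_{n,j}:[0,1]\to[0,1]$, $-b\le j\le a$, be the restrictions to $C$ of the maps $F^b,\dots,F,\mathrm{id},G,\dots,G^a$ of $\Rn^nf$. Here $C$ and $[-l,r]$ are both identified affinely with $[0,1]$. The images are disjoint, and the attractor lies in the set
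\[
\mathcal A=\bigcap_n\ \bigcup_{j_0,\dots,j_n}B_{0,j_0}\circ\dots\circ B_{n,j_n}[0,1].
\]
The conjugacy extends to the map $z\mapsto\tilde z$ on $\mathcal A$ that preserves addresses $(j_n)$. The $B_{n,j}$ are $C^3$ diffeomorphisms onto their images, so we may discard finitely many levels.

Put $s_n=1+|t_n|$ and $S_n=s_0+\dots+s_{n-1}$. Then $S_{n+1}\le K(S_n+1)$. We claim the following, for both maps.
\begin{enumerate}
\item[(a)] We have $e^{-Ks_n}\le DB_{n,j}\le e^{-\beta s_n}$ and $|\Nl B_{n,j}|\le K$. Each gap between consecutive images is at least $1/K$ times as long as either of them.
\item[(b)] The functions $B_{n,j}$ and $\log DB_{n,j}$, and the logarithms of the gap lengths, differ for $f$ and $\tilde f$ by $O(e^{-\beta S_n})$.
\end{enumerate}
The bound on the nonlinearity is \eqref{o2}. If $\kappa=0$, the rest follows from \eqref{o1}, \eqref{box} and exponential convergence to $f^\star$.

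Let $\kappa\ne0$, so that $S_n\le K|t_n|$. The sequence $t_n-\tilde t_n$ is bounded and $\theta_\pm>2$, so \eqref{trec} gives $t_n-\tilde t_n=O(e^{-\beta|t_n|})$. Say $t_n<0$. In \eqref{A1}--\eqref{A3}, $g$ is $\simeq$ a constant. So each $DB_{n,j}$ is $\simeq$ a positive power of $l$ times a positive function, and neither the power nor the function depends on the map. The gap to the left of $G^k(C)$ is $\simeq G^k(-l')$. The gap to the right of $F^k(C)$ is $\simeq F^{k-1}(-l')+l$. Each gap is thus $\simeq$ a fixed multiple of a power of $l$, is comparable to the image on its right, and is longer than the image on its left. All images lie within $O(l^\beta)$ of $0$. This proves (a) and (b).

For $z\in\mathcal A$, define its tails by $z_0=z$ and $z_n=B_{n,j_n}(z_{n+1})$. By (a) and (b), $|z_n-\tilde z_n|\le Ke^{-\beta S_n}$. Let $z,w\in\mathcal A$ have addresses that first differ at level $n$. Then $|z_n-w_n|$ is a sum of gaps and of parts of the images adjacent to them, so
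\[
\log\frac{|\tilde z_n-\tilde w_n|}{|z_n-w_n|}=O(e^{-\beta S_n}),\qquad |z-w|\ge e^{-K(S_n+1)}.
\]
For $k<n$, let $\Delta_k(z,w)$ be the logarithm of the mean slope of $\tilde B_{k,j_k}$ between $\tilde z_{k+1}$ and $\tilde w_{k+1}$, minus the same quantity without tildes. Define $\Delta_k(z,z)$ for all $k$ by using derivatives. Both are $O(e^{-\beta S_k})$, by (a) and (b). By (a), their difference is also $O(e^{-\beta(S_n-S_{k+1})})$. One of $S_k$ and $S_n-S_{k+1}$ is at least $S_n/K-K$. Summing over $k$, we get
\[
\log\frac{|\tilde z-\tilde w|}{|z-w|}=\sum_{k\ge0}\Delta_k(z,z)+O(|z-w|^\beta).
\]
Exchanging $z$ and $w$ shows that the sum is H\"older continuous. By Whitney's extension theorem, the conjugacy extends to a $C^{1+\beta}$ function with positive derivative on $\mathcal A$. Changing this function in finitely many gaps makes it a diffeomorphism.
\end{proof}

\subsection{Parameter universality}

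\begin{proof}[Proof of the Parameter Universality Theorem]
After renormalizing the family finitely many times, we may assume that it has $\eta\in\B$. It is then tame. It is still transversal, since $\T$ is locally the regular zero set of $e\circ\Rn^n$. Let $e_k=e(\Rn^kf_s)$, where $e=\xi-\Gamma(t,\eta)$. Then $s\mapsto e_0$ is a local diffeomorphism, so $\diam I_n\asymp\sup_{I_n}|e_0|$.

\emph{Step 1: shadowing.}
For $s\in I_n$ we have $|e_{n-1}|\le1$ and $|e_k|\le2\eps p^{-2}|e_{k+1}|$. Let $d_k$ be the distance between the $(t,\eta)$--coordinates of $\Rn^kf_s$ and $\Rn^kf_0$. By \eqref{gt} and \eqref{growth}, $d_{k+1}\le2p^2d_k+K|e_{k+1}|$. Since $d_0\le K|e_0|$, it follows that
\begin{equation}\label{shadow}
d_k\le K|e_k|,\qquad 0\le k\le n.
\end{equation}
The $n$-th preimage of any admissible graph is within $(2\eps)^{n-1}$ of $\Gamma$. So for large $n$, Brouwer's theorem gives an $s\in I_n$ for which $\Rn^nf_s$ lies on that graph.

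To compare $e_k$ with $e_{k+1}$, join $\Rn^kf_s$ to the map $f^\circ\in\T_0$ that has the same $(t,\eta)$. Use the path on which $(t,\eta)$ is constant and $\xi'$ moves linearly. Along it $\xi$ changes by $e_k$, and $\xi'$ changes by $e_{k+1}+O(\eps|e_{k+1}|)$.

\emph{Step 2: the case $\kappa=0$.}
Averaging derivatives along this path gives $e_k=T_ke_{k+1}$ for a matrix $T_k$. Let $T^\star$ be the inverse of the action of $D\Rn(f^\star)$ on $E/E^c$; its spectral radius is $1/|\nu_2|$. By \eqref{shadow} and the compactness in Lemma \ref{size}, $T_k$ is as close to $T^\star$ as we like when $k$ is large and $e_{k+1}$ is small. For $s\in I_n$, this covers all but boundedly many $k$. Hence $\limsup(\diam I_n)^{1/n}\le1/|\nu_2|$.

For the lower bound, take a small $e^*\neq0$ in the invariant subspace of $T^\star$ that belongs to the eigenvalues of largest modulus. Compose each component of $\Gamma+e^*$ with a smooth non-positive function that has slope in $[0,1]$ and is the identity on $(-\infty,-2|e^*|]$. The resulting graph is admissible, so Step 1 gives an $s\in I_n$ with $\Rn^nf_s$ on it. Then $|e_n|\le K|e^*|$. By \eqref{shadow} the cutoff is inactive at this map, so $e_n=e^*$.

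Matrices close to $T^\star$ preserve a cone around the chosen subspace. In an adapted norm, they multiply the lengths of its vectors by at least a factor close to $1/|\nu_2|$. Since $|e_k(s)|\le K|s|$ for each fixed $k$, we get $\liminf(\diam I_n)^{1/n}\ge1/|\nu_2|$.

\emph{Step 3: the case $\kappa\ne0$.}
Here $t_k$ refers to $f_0$. By \eqref{shadow}, $t(\Rn^kf_s)=t_k+O(1)$ for $k<n$. Let $k<n$ be large, and say $t_k<0$. By \eqref{A1} and \eqref{A2}, the coefficients in \eqref{FD} satisfy $A_-\asymp1/l$ and $A_+\asymp\Pi/l$.

First let $k\le n-2$. Along the path, $\xi'$ and $t'$ stay within a bounded distance of their values at $f^\circ$. So \eqref{A3} and \eqref{A4} give
\[
A_-x'\asymp r'/l\asymp e^{-|t_{k+1}|},\qquad A_+y'\asymp(r')^\alpha/l=o(r'/l),
\]
and also $\sigma_-\to0$ and $\sigma_+\to1$ as $k\to\infty$. Then \eqref{V2} and its mirror give $L=O(\eps|\pd\xi'|)$ and
\[
\pd\log x'=\pd\xi'_-+R=\pd\xi'_-+\pd\xi'_+/\alpha+O(\eps|\pd\xi'|).
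\]
Substituting in \eqref{FD}, we find a number $\gamma_k\asymp e^{-|t_{k+1}|}$ such that
\[
e_k=\gamma_k\big[(e_{k+1,-}+e_{k+1,+}/\alpha,\ 0)+O(\eps|e_{k+1}|)\big].
\]
So $|e_k|\le Ke^{-|t_{k+1}|}|e_{k+1}|$. If $|e_{k+1,-}|\le|e_{k+1,+}|/(2\alpha)$, then the two sides are comparable, and $e_k$ satisfies the mirror of this cone condition. That is the condition needed at the preceding level.

Now let $k=n-1$. By \eqref{A3}, $x'\le r'\le K(\Pi l)^{1/\alpha}$, and $A_+y'\le K\Pi=o((\Pi l)^{1/\alpha}/l)$. Hence \eqref{FD} gives
\[
|e_{n-1}|\le K(\Pi l)^{1/\alpha}/l\asymp\exp\big(-(1-\alpha^{-b-1})|t_n|\big).
\]
By Step 1 there is an $s\in I_n$ with $\xi(\Rn^nf_s)=0$. For this map $y'=l'$, so $x'=r'\asymp(\Pi l)^{1/\alpha}$. For $f^\circ$, on the other hand, \eqref{A3} and \eqref{A4} give $x'=o((\Pi l)^{1/\alpha})$. So for this $s$ the bound is attained up to a constant, and $e_{n-1}$ satisfies the cone condition.

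Multiplying these estimates, we get for $t_n>0$
\[
\log\diam I_n=-\sum_{k<n}|t_k|-(1-\alpha^{-b-1})|t_n|+O(n),
\]
and the mirror for $t_n<0$. Substituting $t_k=\theta^k(\kappa)+O(1)$ and summing the geometric series gives $\Omega_\pm$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} A. Avila and M. Lyubich, \emph{The full renormalization horseshoe for unimodal maps of higher degree: exponential contraction along hybrid classes}, Publ. Math. IH\'ES 114 (2011).
\bibitem{FMP} E. de Faria, W. de Melo and A. Pinto, \emph{Global hyperbolicity of renormalization for $C^r$ unimodal mappings}, Ann. of Math. 164 (2006).
\bibitem{G} D. Gaidashev, \emph{Renormalization for Lorenz maps of monotone combinatorial types}, arXiv:1204.2504.
\bibitem{GG} D. Gaidashev and I. Gorbovickis, \emph{Complex a priori bounds for Lorenz maps}, arXiv:2002.05807.
\bibitem{KvS} O. Kozlovski and S. van Strien, \emph{Asymmetric unimodal maps with non-universal period-doubling scaling laws}, arXiv:1907.05812.
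\bibitem{LM} M. Lyubich and J. Milnor, \emph{The Fibonacci unimodal map}, J. Amer. Math. Soc. 6 (1993).
\bibitem{MP} M. Martens and L. Palmisano, \emph{Invariant manifolds for non-differentiable operators}, arXiv:1704.06328.
\bibitem{MPW} M. Martens, L. Palmisano and B. Winckler, \emph{The rigidity conjecture}, arXiv:1612.08939.
\bibitem{MW14} M. Martens and B. Winckler, \emph{On the hyperbolicity of Lorenz renormalization}, Comm. Math. Phys. 325 (2014).
\bibitem{MW} M. Martens and B. Winckler, \emph{Instability of renormalization}, arXiv:1609.04473.
\bibitem{dMvS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.
\bibitem{W1} B. Winckler, \emph{A renormalization fixed point for Lorenz maps}, Nonlinearity 23 (2010).
\bibitem{W2} B. Winckler, \emph{The Lorenz Renormalization Conjecture}, arXiv:1805.01226.
\bibitem{Y} M. Yampolsky, \emph{Hyperbolicity of renormalization of critical circle maps}, Publ. Math. IH\'ES 96 (2002).
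\end{thebibliography}
\end{document}
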